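# Coisotropic branes on Calabi–Yau manifolds of full holonomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that compact Calabi–Yau manifolds of holonomy $SU(n)$, $n\geq3$, can carry calibrated A-branes which are not Lagrangian. This settles an existence question going back to Kapustin and Orlov. Our examples include five-dimensional branes in Ricci-flat quintic threefolds, which bound and yet minimise the Dirac–Born–Infeld energy in their charge class. The construction rests on a persistence theorem for calibrated A-branes, whose ellipticity we derive from the spinorial description of generalised calibrations.

## 1 Introduction

In this paper, we construct non-Lagrangian supersymmetric A-branes on compact Calabi–Yau manifolds of full holonomy.

Recall that on a Calabi–Yau $n$-fold $(X,\omega,\Omega)$ the forms $\operatorname{Re}(e^{-i\theta}\Omega)$ calibrate the special Lagrangian submanifolds [11]. Kapustin and Orlov [15] discovered a larger class of A-branes. These are pairs $(L,F)$, where $L$ is coisotropic of dimension $n+2k$ and $F$ is a closed 2-form such that $F+i\omega$ is holomorphic symplectic transversally to the characteristic foliation. Kapustin and Li [14] identified the analogue of the special Lagrangian condition: $\Omega\wedge F^k$ must have constant phase along $L$.

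The standard examples with $k>0$ live on tori, hyperkähler manifolds and their products. Whether any exist on a simply connected Calabi–Yau threefold has been open since [15]. There $L$ must be a real hypersurface, and $H_5(X)=0$. This has often been taken as a reason to disregard such branes, see for instance [2]. On the other hand, Font, Ibáñez and Marchesano [9] found flat examples on a toroidal orbifold and argued that flux can stabilise a homologically trivial cycle. To our knowledge, no example was known on a smooth compact manifold of holonomy $SU(n)$, $n\geq3$.

One difficulty is that the brane equations are overdetermined: a hypersurface close to a brane need not support any admissible $F$. We therefore prescribe the abstract manifold $L$ with its transverse structure, and solve for its embedding.

The tool which makes this work comes from the theory of generalised calibrations of Gmeiner and Witt [10] (see also [17], [19]). They observed that the volume element of $L$, twisted by $e^F$ and divided by the energy density, lies in the Pin group. The calibration inequality thereby becomes the Cauchy–Schwarz inequality for spinors. For the form $\Omega$, equality holds exactly on A-branes, and these are permuted by the symplectic group. We show that this forces the equations for the embedding to be elliptic and unobstructed (Lemma 3.1 and Theorem 3.2).

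Our main result is the following (cf. Theorem 5.4).

- For every $n\geq3$ there is a non-empty open set of smooth hypersurfaces of degree $n+2$ in $\mathbb P^{n+1}$ whose Ricci-flat metrics admit embedded calibrated A-branes of dimension $n+2$. For $n=3$ these are circle bundles over a K3 surface inside a quintic.
- The branes are null-homologous, but minimise the energy among all branes of the same charge.
- In the Kähler class $\lambda H$, with $H$ the hyperplane class and $\lambda$ large, at least $c\lambda^{21}$ of them have integral flux.

Consequently, *every* smooth quintic of large volume contains coisotropic A-branes in the purely symplectic sense of [15], and their charges span its third homology (Corollary 5.5).

The main result uses the work of Sun and Zhang [21] on degenerating Ricci-flat metrics. We also give a second construction, independent of [21], which by itself answers the existence question. It yields embedded branes in Borcea–Voisin threefolds, and immersed branes with $k=2$ in a fivefold of holonomy $SU(5)$ (Theorem 4.1).

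For $k=0$, our persistence theorem reduces to a familiar consequence of McLean's work [20]. First-order deformations of calibrated branes were studied in [18], and deformations of coisotropic branes without the phase condition in [16]. The idea of lifting a submanifold from a divisor to the end of a Tian–Yau manifold is taken from Collins, Jacob and Lin [8], who used it for special Lagrangians.

The paper is organised as follows. Section 2 recalls A-branes and their spinorial characterisation. Section 3 develops the deformation theory. Sections 4 and 5 apply it to resolved orbifolds and to projective hypersurfaces respectively.

## 2 Calibrated A-branes

### 2.1 Basic setup

A *Calabi–Yau structure* on a manifold $N^{2n}$ is a pair of closed forms $(\omega,\Omega)$ modelled at each point on $\sum dx_l\wedge dy_l$ and $dz_1\wedge\dots\wedge dz_n$. It determines a complex structure $J$ and a Ricci-flat metric $g$.

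A *brane* $(L,F)$ consists of an immersion $j:L\to N$ of a closed, connected, oriented manifold and a closed 2-form $F$ on $L$, the *flux*. Its energy is
$$
\mathcal E(L,F)=\int_L\sqrt{\det(j^*g+F)}\;\mathrm{vol}_L ,
$$
where the determinant is taken in an orthonormal basis. The flux is *integral* if $[F]/2\pi$ is an integral class. In this case $F$ is the field strength of a $U(1)$-connection.

**Definition 2.1.** Let $\dim L=n+2k$.

(i) A *transverse structure of type $k$* on $L$ is a closed complex 2-form $\sigma=F+i\beta$ such that $F$ and $\beta$ have the same kernel $K\subset TL$, of codimension $4k$, and $(\beta^{-1}F)^2=-1$ on $TL/K$.

(ii) An *A-brane of type $k$* is a brane $(L,F)$ for which $F+ij^*\omega$ is such a structure.

(iii) An A-brane is *calibrated with phase $\theta$* if $e^{-i\theta}j^*\Omega\wedge F^k$ is real and positive.

The rank $n-2k$ of $K$ equals the codimension of $L$. Hence $K$ is the symplectic orthogonal of $TL$, and an A-brane is coisotropic. If $(L,F)$ is calibrated for $(\omega,\Omega)$, then $(L,\lambda F)$ is calibrated for $(\lambda\omega,\lambda^{n/2}\Omega)$ whenever $\lambda>0$. Also, $(L,F)$ is calibrated for the conjugate structure $(-\omega,\overline\Omega)$, after adjusting the orientation or phase.

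**Example.** Let $Q^{4k}$ be compact hyperkähler with Kähler form $\omega_Q$ and parallel holomorphic symplectic form $\Omega_Q$, normalised as usual. Then $\operatorname{Re}\Omega_Q+i\omega_Q$ is holomorphic symplectic for another complex structure of the hyperkähler family. So $(Q,\operatorname{Re}\Omega_Q)$ is a calibrated A-brane of type $k$ in $Q$.

### 2.2 The spinorial criterion

Conditions (i) and (ii) have an obvious meaning for a subspace $L\subset\mathbb C^n$ with $F\in\Lambda^2L^*$, and we then speak of a *linear A-brane*. The next proposition is the case $\rho=\Omega$ of the criterion in [10, Section 3.2], compare also [14], [17]. We include the proof, since everything else depends on it.

**Proposition 2.2.** *Let $L\subset\mathbb C^n$ be a real subspace with unit volume multivector $\xi$, and let $F\in\Lambda^2L^*$. Then*
$$
|(\Omega\wedge e^F)(\xi)|\leq\sqrt{\det(g|_L+F)},\tag{1}
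$$
*with equality if and only if $(L,F)$ is a linear A-brane.*

**Proof.** Let $\epsilon_1,\dots,\epsilon_n$ be the standard basis of $\mathbb C^n$. The Clifford algebra of $\mathbb R^{2n}$ acts on $\Lambda^*_{\mathbb C}\mathbb C^n$ by $v\cdot\psi=v\wedge\psi-v\lrcorner\psi$. Consider the unit spinors $\Psi_0=1$ and $\Psi_1=\epsilon_1\wedge\dots\wedge\epsilon_n$. Their lines are characterised by being annihilated by all $v+iJv$ and all $v-iJv$ respectively. Testing on monomials in the $\epsilon_l$ and $J\epsilon_l$ shows that, for any multivector $\tau$, the coefficient of $\Psi_1$ in $\tau\cdot\Psi_0$ is $\Omega(\tau)$.

Write $\xi=e_1\wedge\dots\wedge e_d$ in an orthonormal basis with $F=\sum f_l\,e^{2l-1}\wedge e^{2l}$. Put
$$
\tau=\prod_l(f_l+e_{2l-1}\cdot e_{2l}),
$$
multiplied by $e_d$ if $d$ is odd. Then $\Omega(\tau)=(\Omega\wedge e^F)(\xi)$. Moreover, $\tau$ is a product of unit vectors times
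$$
\prod_l(1+f_l^2)^{1/2}=\sqrt{\det(g|_L+F)}.
$$
So (1) is the Cauchy–Schwarz inequality, and equality means that $\tau\cdot\Psi_0$ is proportional to $\Psi_1$.

Regard $F$ as a skew endomorphism of $L$. Up to sign, conjugation by $\tau$ acts on vectors by the gluing matrix
$$
\mathcal R=(1-F)(1+F)^{-1}\ \text{ on }L,\qquad \mathcal R=-1\ \text{ on }L^\perp .
$$
Comparing annihilators, equality holds precisely if $\mathcal RJ=-J\mathcal R$.

The $(+1)$- and $(-1)$-eigenspaces of $\mathcal R$ are $\ker F$ and $L^\perp$. The relation $\mathcal RJ=-J\mathcal R$ therefore requires $\ker F=JL^\perp$, which is the symplectic orthogonal of $L$. Granted this, the orthogonal complement $W$ of $\ker F$ in $L$ is complex. On $W$ the relation reads
$$
0=(1-F)J(1+F)+(1+F)J(1-F)=2(J-FJF),
$$
that is, $(J^{-1}F)^2=-1$. These are the conditions defining a linear A-brane. ∎

### 2.3 Energy and charge

The *charge* of a brane in a compact Calabi–Yau manifold $X$ is the class in $H_n(X;\mathbb R)$ given by $[\eta]\mapsto\int_Lj^*\eta\wedge e^F$. Integrating (1) gives the usual consequence.

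**Corollary 2.3.** *A calibrated A-brane has non-zero charge and minimises $\mathcal E$ among all branes, of any dimension, with the same charge.*

**Remark.** This does not require $[L]\neq0$. If $L$ bounds a domain, Stokes' theorem merely shows that $F$ has no closed extension to it.

## 3 Deformations

### 3.1 Ellipticity

For a calibrated A-brane of phase $\theta$ and $v\in j^*TN$, we define the top degree form
$$
b(v)=j^*\big(\iota_v\omega\wedge\operatorname{Im}(e^{-i\theta}\iota_v\Omega)\big)\wedge F^k .
$$

**Lemma 3.1.** *If $v\notin K$, then $b(v)\neq0$. Hence $b$ is a definite quadratic form on any complement of $K$ in $j^*TN$.*

**Proof.** We work in one tangent space. As $v\notin K$, the form $\alpha=\iota_v\omega|_L$ is non-zero. The transvections
$$
A_t(x)=x+t\,\omega(v,x)v,\qquad t\in\mathbb R,
$$
are symplectic. So $A_tL$, together with $F_t=A_{-t}^*F$, is a linear A-brane for every $t$.

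We have $A_t^*\Omega=\Omega+t\,\iota_v\omega\wedge\iota_v\Omega$. The equality case of Proposition 2.2 thus yields
$$
|a_0+ta_1|=k!\,|A_t\xi|\sqrt{\det(g|_{A_tL}+F_t)},\tag{2}
$$
where $a_0=(\Omega\wedge F^k)(\xi)$ and $a_1=(\iota_v\omega\wedge\iota_v\Omega\wedge F^k)(\xi)$.

The right hand side of (2) never vanishes. We claim that it is unbounded.

- If $v\notin L$, then $A_t\xi=\xi+t\,v\wedge(\alpha\lrcorner\xi)$ is unbounded, while the determinant is at least one.
- If $v\in L$, then $A_t\xi=\xi$ and $F_t=F-t\,\alpha\wedge\iota_vF$. The forms $\alpha$ and $\iota_vF$ are independent, because $\beta^{-1}F$ has no real eigenvector. So the determinant is unbounded.

It follows that $a_1\neq0$ and that $a_0+ta_1$ has no real zero. Thus $a_1/a_0$ is not real, and
$$
b(v)(\xi)=|a_0|\operatorname{Im}(a_1/a_0)\neq0.\qquad∎
$$

### 3.2 Persistence

In Section 5 we shall need to know how the admissible size of a perturbation depends on the geometry. We therefore fix the following data:

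- an immersion $j:L\to N$ with $d=\dim L=n+2k$;
- a subbundle $K\subset TL$ of rank $n-2k$, and a complement $V$ of $K$ in $j^*TN$;
- background metrics, a compact neighbourhood of $j(L)$, and an integer $s>d/2+2$.

We write $\|\cdot\|$ for the $C^{s+2}$-norm on $L$ or on this neighbourhood. For a small section $v$ of $V$, we put $j_v=\exp_j(v)$.

A triple $(\omega,\Omega,\sigma)$ is called *$\Lambda$-bounded* if it makes $j$ a calibrated A-brane with kernel $K$, and
$$
\|\omega\|,\|\Omega\|,\|\sigma\|\leq\Lambda,\qquad\Big|\int_Lj^*\Omega\wedge F^k\Big|\geq\Lambda^{-1},\qquad|b(v)|\geq\Lambda^{-1}|v|^2\ \text{ on }V.
$$
By Lemma 3.1, every calibrated A-brane is $\Lambda$-bounded for some $\Lambda$.

**Theorem 3.2.** *There is a number $M$, depending only on the fixed data, with the following property. Let $(\omega,\Omega,\sigma)$ be $\Lambda$-bounded, where $\Lambda\geq2$. Let $(\omega',\Omega')$ be a Calabi–Yau structure and $\sigma'=F'+i\beta'$ a transverse structure of type $k$ such that*
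$$
\varepsilon=\|\omega'-\omega\|+\|\Omega'-\Omega\|+\|\sigma'-\sigma\|\leq\Lambda^{-M},\qquad[j^*\omega']=[\beta']\in H^2(L;\mathbb R).
$$
*Then there is a smooth section $v$ with $\|v\|_{C^1}\leq\Lambda^{M/2}\varepsilon$ such that $j_v^*\omega'=\beta'$, and $j_v$ with flux $F'$ is a calibrated A-brane for $(\omega',\Omega')$. If $j$ is an embedding, so is $j_v$.*

**Proof.** Let $C$ stand for quantities bounded by a power of $\Lambda$ whose exponent depends only on the fixed data.

Define $\theta'$ as the argument of $\int_Lj^*\Omega'\wedge F'^k$, so that $|e^{i\theta'}-e^{i\theta}|\leq C\varepsilon$. We look for a zero of
$$
\mathcal F(v)=\Big(j_v^*\omega'-\beta',\ \operatorname{Im}(e^{-i\theta'}j_v^*\Omega')\wedge F'^k\Big).
$$
Both components are exact, by the hypothesis on $[\beta']$ and the choice of $\theta'$. Hence $\mathcal F$ maps a ball in the Sobolev space $H^s(V)$ to the Banach space $\mathcal Y$ of pairs of exact forms, of degrees $2$ and $d$ and of class $H^{s-1}$.

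The expression $\mathcal F(v)$ is polynomial in $\nabla v$, with coefficients depending smoothly on $v$, and $H^{s-1}$ is an algebra. So $\mathcal F$ is $C^2$ with second derivative bounded by $C$. Further, $\|\mathcal F(0)\|_{\mathcal Y}\leq C\varepsilon$, and the derivative at $0$ differs by at most $C\varepsilon$ from
$$
\mathcal Dv=(d\alpha,\,d\mathcal B\alpha),\qquad\alpha=j^*\iota_v\omega,\qquad\mathcal B\alpha=\operatorname{Im}(e^{-i\theta}j^*\iota_v\Omega)\wedge F^k.
$$

The bundles $V$ and $T^*L$ have the same rank, and $\alpha\wedge\mathcal B\alpha=b(v)$. The lower bound on $b$ shows that $v\mapsto\alpha$ is an isomorphism whose inverse, with its first $s+1$ derivatives, is bounded by $C$. We may thus regard $\mathcal B$ as a bundle map $T^*L\to\Lambda^{d-1}T^*L$ with the same bounds, for which $\alpha\wedge\mathcal B\alpha$ has constant sign and
$$
|\alpha\wedge\mathcal B\alpha|\geq C^{-1}|\alpha|^2.\tag{3}
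$$

Next we construct a right inverse of $\mathcal D$. Given $(\eta_1,\eta_2)\in\mathcal Y$, let $\alpha_0$ be the coexact primitive of $\eta_1$ for the background metric. By (3) and the Lax–Milgram lemma, the scalar equation
$$
d\mathcal B\,du=\eta_2-d\mathcal B\alpha_0
$$
has a unique solution of mean zero, since its right hand side integrates to zero. The usual $L^2$-estimates, obtained by differentiating the equation and integrating by parts, have constants polynomial in the ellipticity constant and in the norms of the coefficients. Hence
$$
\|u\|_{H^{s+1}}\leq C\|(\eta_1,\eta_2)\|_{\mathcal Y}.
$$
Setting $\alpha=\alpha_0+du$ defines a right inverse $\mathcal G:\mathcal Y\to H^s(V)$ of norm at most $C$.

For $M$ large, the map $y\mapsto y-\mathcal F(\mathcal Gy)$ is therefore a contraction of a ball of radius $C\varepsilon$ in $\mathcal Y$. Its fixed point gives a zero $v$ of $\mathcal F$ with $\|v\|_{H^s}\leq C\varepsilon$. After enlarging $M$, this implies the asserted $C^1$-bound, and $j_v$ is an immersion or embedding along with $j$.

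By (3), the symbol $\alpha\mapsto(\zeta\wedge\alpha,\zeta\wedge\mathcal B\alpha)$ of $\mathcal D$ is injective, with a lower bound $C^{-1}$ for unit covectors $\zeta$. The linearisation of $\mathcal F$ at $v$ then has injective symbol too. As $v$ is of class $C^2$, elliptic regularity shows it to be smooth.

Finally, $j_v^*\omega'=\beta'$ says that $j_v$ is an A-brane. By Proposition 2.2, the real form $e^{-i\theta'}j_v^*\Omega'\wedge F'^k$ vanishes nowhere. It is positive because its integral is. ∎

### 3.3 Integral flux

We say that an A-brane is *modelled on $(Q,h)$* if $\sigma=\pi^*\sigma_Q$, where

- $\pi:L\to Q$ is a fibration over a compact irreducible hyperkähler manifold;
- $\sigma_Q$ is a holomorphic symplectic form on $Q$;
- $[\operatorname{Im}\sigma_Q]$ is a real multiple of the class $h\in H^2(Q;\mathbb Z)$.

**Proposition 3.3.** *Suppose that $(X,\omega,\Omega)$ contains a calibrated A-brane modelled on $(Q,h)$.*

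(i) *For an unbounded set of $\lambda>0$, the structure $(\lambda\omega,\lambda^{n/2}\Omega)$ admits a calibrated A-brane with integral flux.*

(ii) *If the kernel of $\pi^*$ on $H^2(Q;\mathbb R)$ is $\mathbb Rh$, there is $c>0$ such that, for every large $\lambda$, it admits at least $c\lambda^{b_2(Q)-1}$ of them.*

*The new immersions are $C^1$-close to the given one.*

**Proof.** Let $q$ be the Beauville–Bogomolov form of $Q$, which is the intersection form for a K3 surface. Write $[\sigma_Q]=\mathfrak f_0+i\mu_0h$. By the local Torelli theorem [3], every nearby class $\mathfrak f+i\mu h$ with
$$
q(\mathfrak f,h)=0,\qquad q(\mathfrak f)=\mu^2q(h)
$$
is represented by a holomorphic symplectic form $\sigma_Q'$ close to $\sigma_Q$. We apply Theorem 3.2 to $\sigma'=\pi^*\sigma_Q'$, leaving $(\omega,\Omega)$ unchanged.

For (i), keep $\mu=\mu_0$, so that the cohomological condition holds. Rational rays are dense in $h^\perp$, so we can choose $\mathfrak f$ on one of them. Then $\lambda\mathfrak f/2\pi$ is integral for an unbounded set of $\lambda$.

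For (ii), the cohomological condition holds for all $\mu$, since $\pi^*h=0$. Hence every $\mathfrak f$ in a neighbourhood $\mathcal O$ of $\mathfrak f_0$ in $h^\perp$ occurs. For large $\lambda$, the set $\lambda\mathcal O/2\pi$ contains at least $c\lambda^{b_2(Q)-1}$ lattice points. The resulting branes are distinct, because the immersions are all close to $j$ and $\pi^*$ is injective on $h^\perp$. ∎

## 4 Resolved orbifolds

Let $k\in\{1,2\}$ and $\zeta=e^{2\pi i/(k+1)}$. Consider a projective irreducible hyperkähler manifold $Q$ of complex dimension $2k$ with an automorphism $\varphi$ of order $k+1$. We require that $\varphi^*\Omega_Q=\zeta\Omega_Q$, and that the fixed locus is non-empty and complex Lagrangian.

**Examples.** (i) For $k=1$, take the double cover of $\mathbb P^2$ branched over a smooth sextic, with its covering involution.

(ii) For $k=2$, take the variety of lines [4] on a smooth cubic fourfold $x_5^3+f(x_0,\dots,x_4)=0$, with $\varphi$ induced by $x_5\mapsto\zeta x_5$. The fixed locus is the surface of lines on the cubic threefold $f=0$.

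Let $E=\mathbb C/\Gamma$ be an elliptic curve with $\zeta\Gamma=\Gamma$ and coordinate $w$. Put
$$
Y=(Q\times E)/\langle\varphi\times\zeta\rangle.
$$
The form $\Omega_Q^k\wedge dw$ descends to $Y$. Transversally to the singular set, $Y$ is the quotient of $\mathbb C^{k+1}$ by the scalar $\zeta$. Blowing up the singular set thus gives a projective crepant resolution $X$ of dimension $n=2k+1$. For $k=1$ this is the construction of Borcea and Voisin [5], [24].

The space $Y$ is the quotient of $Q\times\mathbb C$ by a group generated by elements with fixed points. So $Y$, and with it $X$, is simply connected. The invariant holomorphic forms on $Q\times E$ have degree $0$ or $n$. By the decomposition theorem [3], every Ricci-flat Kähler metric on $X$ has holonomy $SU(n)$.

**Theorem 4.1.** *The manifold $X$ has Ricci-flat Kähler metrics which admit calibrated A-branes of type $k$ with integral flux, diffeomorphic to $Q\times S^1$. For $k=1$, these are embedded.*

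**Proof.** Choose an invariant ample class $h$ on $Q$, with Ricci-flat form $\omega_Q$, and a flat form $\omega_E$ with rational class. Their sum descends to an orbifold Ricci-flat form $\omega_0$ on $Y$.

Let $\gamma\subset E$ be a closed geodesic which avoids the fixed points of $\zeta$. Then $L=Q\times\gamma$ immerses into the smooth part of $Y$. For $k=1$ it embeds, as $\gamma$ and $-\gamma$ are disjoint. With $F=\operatorname{Re}\Omega_Q$, the example in Section 2.1 shows $(L,F)$ to be a calibrated A-brane modelled on $(Q,h)$.

Let $Z\subset X$ be the exceptional divisor. For small $t>0$ the class $[\omega_0]-t[Z]$ is ample, and we let $\omega_t$ be its Ricci-flat representative. Tosatti [23] proved that when ample classes tend to the pull-back of an ample class under such a contraction, their Ricci-flat forms converge smoothly, on compact sets off the exceptional locus, to the unique singular Ricci-flat form of the contracted variety. Here this says that $\omega_t\to\omega_0$ near $L$. The normalised holomorphic volume forms converge as well, since they differ only by constant factors.

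As $L$ avoids $Z$, the class of $\omega_t$ on $L$ is independent of $t$. So Theorem 3.2, with $\sigma'=\sigma$, provides a calibrated A-brane for $\omega_t$ when $t$ is small. Proposition 3.3 (i) makes its flux integral after rescaling. ∎

## 5 Projective hypersurfaces

We proceed by induction on the dimension. A calibrated A-brane in a Calabi–Yau $n$-fold will be called a *K3-brane* if

- it is embedded and modelled on $(Q,h)$ for a K3 surface $Q$;
- $L$ is obtained from $Q$ by a tower of $n-2$ circle bundles;
- for $n\geq3$, the kernel of $\pi^*$ on $H^2(Q;\m␣R)$ is $\mathbb Rh$.

By the example in Section 2.1, every smooth quartic surface is a K3-brane in itself.

Throughout Sections 5.1 and 5.2, let $n\geq3$ and let $D\subset\mathbb P^n$ be a smooth hypersurface of degree $n+1$. We assume that its Ricci-flat metric in the hyperplane class admits a K3-brane $(L_D,F_D)$, with transverse structure $\sigma_D$.

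### 5.1 The Calabi ansatz

Let $(\omega_D,\Omega_D)$ be a rescaling of this Calabi–Yau structure. Let $P\to D$ be the circle bundle of the normal bundle of $D$, with an invariant 1-form $\vartheta$ such that $d\vartheta=\omega_D$. On $P\times(0,\infty)$, with second coordinate $z$, Calabi's structure [6] is
$$
\omega_{\mathcal C}=d(z\vartheta),\qquad\Omega_{\mathcal C}=(z^{n-1}dz+i\vartheta)\wedge\Omega_D .
$$
Its metric is $z^{n-1}dz^2+z^{1-n}\vartheta^2+z\,g_D$.

Put $L=P|_{L_D}$, and embed it at the level $z=z_0$. We pull $\sigma_D$ back to $L$ and let $\sigma=z_0\sigma_D$.

**Lemma 5.1.** *This is a K3-brane. In the coordinate $z-z_0\in(-1,1)$, and with respect to fixed background data, it is $\Lambda$-bounded with $\Lambda$ polynomial in $z_0\geq2$.*

**Proof.** On $L$ we have
$$
\omega_{\mathcal C}=z_0\omega_D=\operatorname{Im}\sigma,\qquad\Omega_{\mathcal C}\wedge F=iz_0\,\vartheta\wedge\Omega_D\wedge F_D .
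$$
So $L$ is an A-brane of constant phase. The real Euler class of $L\to L_D$ is a non-zero multiple of $[\omega_D|_{L_D}]$. This is proportional to $h$ if $n=3$, and vanishes if $n\geq4$. By the Gysin sequence, the kernel of $\pi^*$ is $\mathbb Rh$.

The norms of the three forms grow polynomially, and the integral of $\Omega_{\mathcal C}\wedge F$ is proportional to $z_0$. It remains to bound $b$ from below.

The kernel $K$ is the sum of the fibre direction and the horizontal lift of the kernel of $\sigma_D$. Let $V$ be the sum of $\mathbb R\partial_z$ and the horizontal lift of a complement to that kernel. Consider the bundle automorphism along $L$ which multiplies $\partial_z$, the fibre direction and the horizontal vectors by
$$
z_0^{(n-1)/2},\qquad z_0^{(1-n)/2},\qquad z_0^{1/2}
$$
respectively. It preserves $TL$, $K$ and $V$. Pointwise, it pulls back the triple $(\omega_{\mathcal C},\Omega_{\mathcal C},\sigma)$ at level $1$ to the triple at level $z_0$. Lemma 3.1 at level $1$ therefore gives a lower bound for $b$ by a power of $z_0$. ∎

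### 5.2 Tian–Yau manifolds

The affine variety $U=\mathbb P^n\setminus D$ carries a complete Calabi–Yau structure $(\omega_U,\Omega_U)$ with exact Kähler form [22]. Its asymptotics are known by [12] and [13, Proposition 3.4]. For a suitable normalisation of $(\omega_D,\Omega_D,\vartheta)$, the end of $U$ can be identified with $P\times(z_1,\infty)$ so that, for some $\delta>0$ and all $l\geq0$,
$$
|\nabla^l(\omega_U-\omega_{\mathcal C})|+|\nabla^l(\Omega_U-\Omega_{\mathcal C})|=O\big(e^{-\delta z^{n/2}}\big)\tag{4}
$$
in the Calabi metric.

**Proposition 5.2.** *The Tian–Yau manifold $U$ contains a K3-brane.*

**Proof.** On $P\times(z_0-1,z_0+1)$, the Calabi metric and a fixed background metric are comparable up to powers of $z_0$, together with their derivatives. By (4), the distance $\varepsilon$ between the two Calabi–Yau structures decays faster than any power of $z_0$. By Lemma 5.1, we have $\varepsilon\leq\Lambda^{-M}$ for large $z_0$.

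Both $\omega_U|_L$ and $\operatorname{Im}\sigma=z_0\,d\vartheta$ are exact. So Theorem 3.2 applies with $\sigma'=\sigma$. ∎

To compare $U$ with compact manifolds, we need to know that its metric essentially determines its Calabi–Yau structure.

**Lemma 5.3.** *The restricted holonomy of $U$ is $SU(n)$. Hence any Calabi–Yau structure inducing its metric equals $(\omega_U,e^{i\phi}\Omega_U)$ or the conjugate of such a structure.*

**Proof.** The group $\pi_1(U)$ is finite cyclic. So the universal cover is Stein and, by (4), has volume growth $r^{2n/(n+1)}$, which is less than quadratic. A Stein manifold has no compact de Rham factor. A non-compact Ricci-flat factor has at least linear growth, and a flat factor $\mathbb C$ has quadratic growth. The cover is therefore irreducible.

By Berger's classification its holonomy is $SU(n)$, or $Sp(n/2)$ with $n\geq4$. In the second case there are three orthonormal parallel 2-forms locally. Now rescale the metric by $z_0^{-1}$ at level $z_0$, unwrap the circle over a ball in $D$, and let $z_0\to\infty$. The limit is an open subset of $D\times\mathbb C$, and inherits these three forms. But $D$ has holonomy $SU(n-1)$ with $n-1\geq3$, so the local parallel 2-forms of $D\times\mathbb C$ span only a plane. ∎

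### 5.3 Degenerating hypersurfaces

Let $f_1,f_2,f$ be general homogeneous polynomials on $\mathbb C^{n+2}$ of degrees $1$, $n+1$ and $n+2$. Consider
$$
X_t=\{f_1f_2+tf=0\}\subset\mathbb P^{n+1},\qquad D=\{f_1=f_2=0\}\subset\{f_1=0\}=\mathbb P^n .
$$
We use the following part of the theorem of Sun and Zhang [21, Theorem 1.1]: *as $t\to0$, suitable rescalings of the Ricci-flat metrics on $X_t$ in the hyperplane class converge, in the pointed Gromov–Hausdorff sense, to the Tian–Yau metric on $\mathbb P^n\setminus D$.*

**Theorem 5.4.** *For every $n\geq3$ there is a non-empty open set $\mathcal U_n$ of smooth hypersurfaces of degree $n+2$ in $\mathbb P^{n+1}$ with the following property. If $X\in\mathcal U_n$, there is $c>0$ such that, for all large real $\lambda$, the Ricci-flat metric in the class $\lambda H$ admits at least $c\lambda^{21}$ embedded, null-homologous, calibrated A-branes of dimension $n+2$ with integral flux.*

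*The set $\mathcal U_3$ contains the quintics $X_t$ for general $f_1,f_2,f$ and all sufficiently small $t\neq0$.*

**Proof.** Let $\mathcal U_2$ be the set of all smooth quartic surfaces. For $n\geq3$, let $\mathcal U_n$ be the set of smooth hypersurfaces whose Ricci-flat metric in the class $H$ admits a null-homologous K3-brane.

This set is open in the classical topology. Indeed, in a local smooth trivialisation of the universal family, the Calabi–Yau structures vary smoothly and their Kähler class is constant. So Theorem 3.2 applies with $\sigma'=\sigma$.

Assume that $\mathcal U_{n-1}$ is non-empty. Since it is open, we can choose general $f_1,f_2,f$ with $D\in\mathcal U_{n-1}$. For $n=3$ this is no restriction. By Proposition 5.2, $U=\mathbb P^n\setminus D$ contains a K3-brane $L$.

Let $U_0\subset U$ be a compact domain which contains $L$ in its interior and onto which $U$ deformation retracts. The Gysin sequence gives $H^2(U_0;\mathbb R)=0$. Also $H_{n+2}(U_0;\mathbb Z)=0$, because $U$ is affine of dimension $n$.

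Take any sequence $t\to0$. The limit in the theorem of Sun and Zhang is a smooth manifold of the same dimension as the Ricci-flat manifolds $X_t$. By [1] and [7], the convergence is therefore smooth. Thus there are embeddings $\Phi_t:U_0\to X_t$ under which the rescaled metrics converge smoothly to the Tian–Yau metric. We may take these embeddings to be defined on an exhaustion of $U$.

The rescaled forms $\omega_t$ and $\Omega_t$ are parallel and of constant length. Along a subsequence, their pull-backs consequently converge to a Calabi–Yau structure inducing the metric of $U$. By Lemma 5.3, $L$ is a K3-brane for this limit structure.

As $H^2(U_0;\mathbb R)=0$, the restriction of $\Phi_t^*\omega_t$ to $L$ is exact, and so is the imaginary part of the transverse structure. Theorem 3.2 now produces a K3-brane in $\Phi_t(U_0)$ for all late members of the subsequence. It is null-homologous since $H_{n+2}(U_0;\mathbb Z)=0$.

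The sequence was arbitrary, and the existence of a K3-brane is invariant under rescaling. Hence $X_t\in\mathcal U_n$ for all small $t\neq0$, which completes the induction. The assertion on integral flux follows from Proposition 3.3 (ii) with $b_2(Q)=22$. ∎

If we drop the phase condition, the restriction on the complex structure disappears.

**Corollary 5.5.** *Let $n\geq3$, and let $\lambda$ be sufficiently large. Every smooth hypersurface $X\subset\mathbb P^{n+1}$ of degree $n+2$, with any Kähler form in the class $\lambda H$, contains embedded A-branes of type $1$ with integral flux and non-zero charge. For $n=3$, their charges span $H_3(X;\mathbb R)$.*

**Proof.** Conditions (i) and (ii) of Definition 2.1 involve only the symplectic form. By Moser's theorem, all the manifolds in question are symplectomorphic. The first claim thus follows from Theorem 5.4 and Corollary 2.3.

For quintics, the monodromy of the universal family acts by symplectomorphisms, and it acts irreducibly on the third homology [25, Chapter 3]. The span of the charges is a non-zero invariant subspace. ∎

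**Remark.** Our construction of *calibrated* branes takes place near a degeneration. We do not know whether every Ricci-flat quintic carries one, or whether branes of type $k\geq3$ occur for holonomy $SU(n)$.
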